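\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate,fullpage}

\newcommand{\E}[1]{\mathcal{E}^{#1}}
\renewcommand{\O}[1]{\mathcal{O}^{#1}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hL}{\hat{L}}
\newcommand{\hthe}{\hat{\theta}}
\newcommand{\tthe}{\tilde{\theta}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\ddbar}{\partial\overline{\partial}}
\newcommand{\CH}{\mathbb{C}\mathrm{H}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\cp}{cap}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[A Penrose inequality in CR geometry]{A Penrose inequality and stability for the mass of 3-dimensional CR manifolds}
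\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Penrose inequality in 3-dimensional CR geometry. If an asymptotically flat pseudohermitian manifold has non-negative Tanaka-Webster scalar curvature and an embeddable compactification, then its mass is at least $c\,\cA^{2/3}$. Here $\cA$ is the least area needed to separate the given end from the other ends, and $c>0$ is an absolute constant. In contrast with the Riemannian case, the best constant is not that of the Schwarzschild model. The idea is to express the mass through the Poisson kernel of the K\"ahler-Einstein metric on a filling. The same formula gives a stability theorem: above a height comparable to the mass, a Stein filling is smoothly close to the complex hyperbolic plane.
\end{abstract}
\maketitle

\tableofcontents

\setlength{\parskip}{0.5em}

\section{Introduction}

Cheng, Malchiodi and Yang \cite{CMY} attached a mass to asymptotically flat 3-dimensional pseudohermitian manifolds. They proved that it is non-negative for blow-ups of closed CR manifolds with positive CR Yamabe constant and non-negative CR Paneitz operator. The analytic input, a solution of the tangential Kohn Laplacian on the blow-up, was supplied by Hsiao and Yung \cite{HY1,HY2}. Takeuchi \cite{Ta} then showed that the Paneitz operator of an embeddable CR manifold is always non-negative, so the positive mass theorem holds for all embeddable manifolds. It fails on the non-embeddable Rossi spheres \cite{CMY2}. For results in higher dimensions see \cite{CCY,CC,CCK} and the survey \cite{Ch}.

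These theorems determine the sign of the mass, but not how much geometry a given mass can hold. In Riemannian geometry there are two answers to that question. The Penrose inequality of Huisken and Ilmanen \cite{HI} and Bray \cite{Br} bounds the area of a horizon by the mass. The stability theorem of Dong and Song \cite{DS} says that a manifold of small mass is nearly flat outside a region with small boundary. As far as we know, neither has had a CR counterpart. In this paper we prove a CR Penrose inequality with an absolute constant, and a stability theorem for the complex surface that the CR manifold bounds. We also show that the literal translation of the Riemannian inequality, with equality for the Schwarzschild model, is false.

The Riemannian results closest to ours are those of Herzlich \cite{He}, where the constant depends on the geometry, and of Dong and Song \cite{DS} and Allen, Bryden, Kazaras and Khuri \cite{ABKK}, where it does not. The last two start from harmonic coordinates whose Hessians are controlled by the mass \cite{BKKS}, and use them to import the Euclidean isoperimetric inequality. In CR geometry, the solution of the Kohn Laplacian in \cite{HY2} supplies only the horizontal coordinate. It gives no information in the Reeb direction, along which the manifold might collapse. The CR Yamabe constant is no substitute, since it can be arbitrarily small. So the main difficulty is to find a Sobolev inequality with an absolute constant.

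We find it in a filling of the CR manifold. The Poisson kernel of the Cheng-Yau metric, with pole at the point at infinity, determines a contact form. A divergence identity shows that the mass controls both the distance from this contact form to the given one, and the deviation of the Poisson kernel from that of the complex hyperbolic plane. The identity is in the tradition of Jerison and Lee \cite{JL}, and of Munteanu's integral estimate for harmonic functions on K\"ahler manifolds \cite{Mu}. It gives in passing another proof of the known inequality $m\geq 0$. A continuity argument, based on the regularity theorem of Cheeger and Naber \cite{CN}, then shows that the filling does not collapse above a height comparable to the mass. Harmonic extension carries this information back to the boundary. The method does not give the best constant, or even an explicit one, and we do not prove Gromov-Hausdorff convergence of the CR manifolds themselves.

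Sections~\ref{sect:def} and~\ref{sect:mass} fix notation and recall the mass, and Section~\ref{sect:result} states the results. Section~\ref{sect:lap} constructs harmonic functions on a Stein filling. Section~\ref{sect:eg} treats a model case, and contains the counterexample mentioned above. In Section~\ref{sect:red} the Penrose inequality is reduced to a mass formula and a Sobolev inequality. These are proved in Sections~\ref{sect:formula} and~\ref{sect:sob} respectively. Between them, Section~\ref{sect:stab} proves the non-collapsing and the stability theorem.

\section{Notation for CR manifolds and their fillings} \label{sect:def}

We use the conventions of \cite{HY2}. Throughout, $\hM$ is a closed connected strongly pseudoconvex CR manifold of dimension 3, \emph{embeddable} in some complex Euclidean space. For a contact form $\theta$ we write $dV_\theta=\theta\wedge d\theta$. If $Z$ is a $(1,0)$ vector with $-i\,d\theta(Z,\overline Z)=1$, then $|\nabla_b v|^2=2|Zv|^2$ for real $v$. We put
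$$
\cD_\theta(v)=\int |\nabla_b v|^2\,dV_\theta .
$$
The sublaplacian $\Delta_b$ is the non-negative operator associated with $\cD_\theta$. The Tanaka-Webster scalar curvature is $R_\theta$, and the conformal sublaplacian $L_\theta=4\Delta_b+R_\theta$ satisfies $R_{u^2\theta}=u^{-3}L_\theta u$. We assume that the CR Yamabe constant of $\hM$ is positive, which means that $L_\theta$ is a positive operator.

The area of a surface is the $p$-area of \cite{CHMY}, normalized so that the coarea formula reads
$$
\int |\nabla_b v|\,dV_\theta=\int_{\mathbb R}\Area(\{v=s\})\,ds .
$$
Replacing $\theta$ by $u^2\theta$ multiplies the densities of energy, area and volume by $u^2$, $u^3$ and $u^4$.

By Lempert \cite[Theorem 8.1]{Le}, $\hM$ bounds a relatively compact strongly pseudoconvex domain $X$ in a complex surface. Defining functions $\varphi$ are taken positive in $X$, and induce the contact forms $\theta_\varphi=\frac i2(\partial\varphi-\overline\partial\varphi)|_{\hM}$. The model is
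$$
\varphi_0=2(\im w-|z|^2),\qquad (z,w)\in\mathbb C^2 .
$$
The domain $\{\varphi_0>0\}$ with the K\"ahler form $-i\ddbar\log\varphi_0$ is the complex hyperbolic plane $\CH$. Its boundary is the Heisenberg group $\mathbb H^1$, with $t=\re w$ and contact form $\theta_0=dt-i(\overline z\,dz-z\,d\overline z)$.

The letters $C,c,C_0,\dots$ denote \emph{absolute} positive constants. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the manifold and on the other data at hand.

\section{Asymptotically flat manifolds and their mass} \label{sect:mass}

Fix $p\in\hM$, and holomorphic coordinates $(z,w)$ centered at $p$. Give $z$ weight 1 and $w$ weight 2, and let $\O{k}$ denote the smooth functions vanishing to weighted order $k$ at $p$. We say that the coordinates and a contact form $\hthe$ are \emph{normal} if some defining function satisfies
$$
\varphi=\varphi_0+\O{6},\qquad \hthe=(1+\O{4})\,\theta_\varphi .
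$$
The Chern-Moser normal form gives such a choice, which locally depends smoothly on $p$ and on the complex structure. One is also obtained from the CR normal coordinates $(z',t')$ used in \cite{CMY,HY2}. There $\overline Zz'\in\O4$ and $\overline Z(t'+i|z'|^2)\in\O5$, so subtracting holomorphic polynomials one weight at a time produces CR functions $z=z'+\O5$ and $w=t'+i|z'|^2+\O6$.

Let $r=|w|^{1/2}$ near $p$, extended to a smooth positive function on $\Xbar\setminus\{p\}$. Let $\E{k}$ be the space of functions $f$ on $\hM\setminus\{p\}$, or on $\Xbar\setminus\{p\}$, that are smooth and for which $\lambda^{-k}f(\lambda z,\lambda^2w)$ stays bounded in $C^\infty$ on $\{1\le r\le 2\}$ as $\lambda\to0$. Write $\hL=L_{\hthe}$. Then $\hL r^{-2}$ is $32\pi\delta_p$ plus a function in $\E0$, and the Green's function, normalized by $\hL G=32\pi\delta_p$, has an expansion
$$
G=r^{-2}+A+\E{\tau}\qquad(0<\tau<1).
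$$

Now let $\Lambda\subset\hM\setminus\{p\}$ be compact, possibly empty, and let $M=\hM\setminus(\{p\}\cup\Lambda)$. We call $(M,\theta)$ \emph{asymptotically flat} if $\theta=W^2\hthe$, where $W$ is smooth and positive on $M$, tends to $+\infty$ at $\Lambda$, and satisfies near $p$
$$
W=r^{-2}+m+\E{\tau}\quad\text{for some }\tau\in(0,1).
$$
The constant $m$ is the \emph{mass}; up to a positive numerical factor it is the mass of \cite{CMY}. The point $p$ is the asymptotically flat end, and $\Lambda$ represents the other ends, on whose geometry nothing more is assumed. The blow-up studied in \cite{CMY,HY2} is the case $W=G$, where $m=A$.

Suppose $\Lambda=\emptyset$, let $f=r^{-2}+a+\E{\tau}$ be positive, and put $u=f/W$. Then $uL_\theta u\,dV_\theta=f\hL f\,dV_{\hthe}$, and $W^2\nabla_bu$ agrees with $(m-a)\nabla_br^{-2}$ to leading order at $p$, the gradients being taken for $\hthe$. Integration by parts therefore gives
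\begin{equation}\label{eq:parts}
4\cD_\theta(u)+\int_M R_\theta u^2\,dV_\theta=\int_M f\hL f\,dV_{\hthe}+32\pi(m-a).
\end{equation}

\section{Statement of main results} \label{sect:result}

For a compact set $K$ with $\Lambda\subset K\subset\hM\setminus\{p\}$, let
$$
\cA(K)=\inf\bigl\{\Area(\partial U)\colon U\subset\hM\text{ open with smooth boundary},\ K\subset U,\ p\notin\overline U\bigr\},
$$
the area being that of $\theta$. Thus $\cA(\Lambda)$ is the area of the horizon, that is, the least area needed to separate $p$ from the other ends.

\begin{thm}\label{thm:penrose}
There is an absolute constant $C$ such that every asymptotically flat $(M,\theta)$ with $R_\theta\ge0$ satisfies
$$
\cA(\Lambda)^{2/3}\le C\,m .
$$
\end{thm}

The exponent is forced by scaling. Embeddability cannot be omitted: on a Rossi sphere with $A<0$ \cite{CMY2}, adding to $G$ a small multiple of a second Green's function gives a scalar-flat manifold with two ends and negative mass.

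Theorem~\ref{thm:penrose} will follow from a statement that has content even when there is only one end. If $\Lambda=\emptyset$ and $K\subset M$ is compact, let $\cp(K)$ be the infimum of $\cD_\theta(\phi)$ over smooth $\phi$ with $\phi\ge1$ on $K$ and $\phi\to0$ at $p$.

\begin{thm}\label{thm:cap}
There is an absolute constant $C$ such that, if $\Lambda=\emptyset$ and $R_\theta\ge0$, then every compact $K\subset M$ satisfies
$$
\cA(K)^{2/3}\le C\bigl(m+\cp(K)\bigr).
$$
\end{thm}

Next suppose $X$ is Stein, and let $g$ be its complete K\"ahler-Einstein metric, with $\mathrm{Ric}=-3g$. Let $P$ be the Poisson kernel with pole $p$. This is the positive harmonic function that tends to $0$ on $\hM\setminus\{p\}$ and satisfies $|w|^4P/\varphi^2\to1$ at $p$. We call $h=\sqrt P$ the \emph{height}. In the model, after the inversion that sends $p$ to infinity, $h=\varphi_0$.

We say that $X$ is \emph{$\eps$-hyperbolic at $x$} if a ball of radius $1/\eps$ in $\CH$ embeds smoothly in $X$, with center at $x$, so that the two metrics and the two complex structures are $\eps$-close in $C^{\lceil1/\eps\rceil}$.

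\begin{thm}\label{thm:stab}
For each $\eps>0$ there is a constant $C_\eps$, depending only on $\eps$, with the following property. If $X$ is Stein and $(M,\theta)$ is asymptotically flat with $R_\theta\ge0$, then $X$ is $\eps$-hyperbolic at every point $x$ with $h(x)>C_\eps m$. Moreover, the embedding can be chosen so that $h/h(x)$ is $\eps$-close to $\varphi_0$.
\end{thm}

Letting $p$ vary, we obtain a result for closed manifolds. Fix a contact form $\hthe$, and compute $A(p)$ with a normal contact form that agrees with $\hthe$ at $p$. The total mass
$$
\mathfrak m(\hM)=\int_{\hM}A(p)^2\,dV_{\hthe}(p)
$$
does not depend on $\hthe$. It is the CR analogue of the volume of the metric of Habermann and Jost \cite{HJ}.

\begin{cor}\label{cor:sphere}
\begin{enumerate}[(a)]
\item For each $\eps>0$ there is $\eps'>0$ such that, if $X$ is Stein and $\mathfrak m(\hM)<\eps'$, then $X$ is $\eps$-hyperbolic at every point.
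\item There is an absolute constant $c>0$ such that, if $\pi_1(\hM)$ is finite and $\mathfrak m(\hM)<c$, then $\hM$ is diffeomorphic to $\mathbb S^3$.
\end{enumerate}
\end{cor}

\section{Solution of the Laplace equation on a Stein filling} \label{sect:lap}

In this section $X$ is Stein. For a K\"ahler metric with form $\omega$ we use unitary frames and sum over repeated indices. We write
$$
\Delta f=f_{i\bar i},\qquad \langle\alpha,\beta\rangle=\re\alpha_i\overline{\beta_i},\qquad \dv\alpha=\re\alpha_{i,\bar i},\qquad dV=\tfrac12\omega^2,\qquad S_{i\bar j}=R_{i\bar j}+3g_{i\bar j},
$$
where $\alpha,\beta$ are $(1,0)$ forms.

In each holomorphic chart at the boundary, Fefferman \cite{Fe} constructs a defining function $\varphi$ whose Monge-Amp\`ere determinant equals that of $\varphi_0$ up to $O(\varphi^3)$. These functions can be chosen so that the forms $-i\ddbar\log\varphi$ fit together to a K\"ahler form $\omega_F$ on a collar. In normal coordinates the construction gives $\varphi=\varphi_0+\O6$. Unless we say otherwise, $\varphi$ is from now on a global defining function that equals this one near $p$.

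We use the theorem of Cheng and Yau \cite{CY}; see also \cite{LM}, and \cite{vC} for domains in manifolds. It says that $X$ has a complete K\"ahler-Einstein metric $g$, whose form on a collar is $\omega_F+i\ddbar f_0$, where $f_0$ and each of its covariant derivatives are $O(\varphi^2)$.

To avoid the logarithmic terms in $f_0$, we multiply it by $\eta(\varphi/\delta)$, where $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. For small $\delta>0$ this defines a complete K\"ahler metric $g_\delta$, whose form is $\omega_F$ on $\{\varphi\le\delta\}$. We put $g_0=g$. Uniformly in $\delta$,
\begin{equation}\label{eq:S}
|g_\delta-g|+|S|\lesssim\varphi^2,\qquad\text{and both vanish on }\{\varphi\ge2\delta\}.
\end{equation}
Below, $\Delta$, $dV$ and $S$ refer to $g_\delta$.

We recall the form of $\omega_F$ from \cite{GL}. Let $\varphi$ be Fefferman's function in a chart. Choose $(1,0)$ fields $Z,\xi$ with
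$$
Z\varphi=0,\qquad \xi\varphi=1,\qquad -\ddbar\varphi(Z,\overline Z)=1,\qquad \ddbar\varphi(\xi,\overline Z)=0,
$$
and set $\kappa=-\ddbar\varphi(\xi,\overline\xi)$. For real $f\in C^\infty(\Xbar)$,
\begin{equation}\label{eq:metric}
|\partial f|^2=\varphi|Zf|^2+\frac{\varphi^2}{1+\kappa\varphi}|\xi f|^2,\qquad
\Delta f=-\varphi\bigl(\tfrac12\Delta_bf+\re\xi f\bigr)+O(\varphi^2).
\end{equation}
On the boundary $R_{\theta_\varphi}=2\kappa$ \cite{LL}. For any defining function, $\varphi^3dV$ is a smooth positive density, and $\Delta\varphi^s\in s(s-2)\varphi^s+\varphi^{s+1}C^\infty$.

Statements like the next lemma are well known \cite{LM,GL,EMM}. We include a short proof, using the inflation device of Forelli, Rudin and Ligocka \cite{Lig}.

\begin{lem}\label{lem:reg}
Let $\delta>0$. Suppose that near a boundary point $f=O(\varphi^2)$ and $\Delta f\in\varphi^3C^\infty$. Then $f/\varphi^2$ is smooth up to the boundary near that point, with estimates that are stable under small smooth perturbations of $\varphi$. If $f$ is positive and harmonic, then $f/\varphi^2>0$ on the boundary.
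\end{lem}

\begin{proof}
Take $\varphi$ as in \eqref{eq:metric}. The function $k=f/\varphi^2$ satisfies
$$
\dv(\varphi^4\partial k)=\varphi^2\Delta f-f\Delta\varphi^2=\varphi^5(a_1+a_2k)
$$
with $a_1,a_2$ smooth. Use coordinates $(\varphi,x)$ in which $\partial/\partial\varphi=\re\xi$, and substitute $\varphi=|\zeta|^2$ with $\zeta\in\mathbb R^6$. Then $\varphi^5dV$ becomes a smooth positive density in $(\zeta,x)$. By \eqref{eq:metric}, $\varphi^{-1}|\partial k|^2=\sum(X_jk)^2$, where the $X_j$ are $\re Z$, $\im Z$, and smooth positive multiples of $\partial/\partial\zeta_l$ and $\zeta_l\im\xi$. These fields satisfy H\"ormander's condition.

Thus $k$ is a bounded solution of $\sum X_j^*X_jk=-a_1-a_2k$ off $\{\zeta=0\}$. That set has codimension 6, so the equation holds across it in the sense of distributions. By H\"ormander's theorem $k$ is smooth, with stable estimates. Being radial in $\zeta$, it is a smooth function of $(|\zeta|^2,x)$. The last assertion is Bony's strong maximum principle.
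\end{proof}

We also need a barrier. For large $K$, we have $\Delta_g(\varphi^2-K\varphi^3)\le-\varphi^3$ in a thin collar. Composing this function with a concave function that becomes constant gives a positive superharmonic function on $X$ comparable to $\varphi^2$. Exhaustion therefore gives a positive solution of $\Delta_gB_0=-\varphi^3$, which is $O(\varphi^2)$ together with its covariant derivatives. By \eqref{eq:S}, $\Delta B_0\le-\varphi^3/2$ for all small $\delta$.

\begin{lem}\label{lem:dir}
Let $\delta>0$, and let $v\in C^\infty(\hM)$ vanish near $p$. Then $v$ has a harmonic extension $F=F_1+F_2\,\varphi^2\log\varphi$ with $F_1,F_2\in C^\infty(\Xbar)$, and $F\in\varphi^2C^\infty$ near $p$.
\end{lem}

\begin{proof}
The indicial roots of $\Delta$ are $0$ and $2$. As in \cite{GL}, solving order by order gives a function of the stated form that vanishes near $p$, and whose Laplacian vanishes to infinite order on $\hM$. The barrier $B_0$ gives a correction that is $O(\varphi^2)$, and Lemma~\ref{lem:reg} applies to it.
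\end{proof}

\begin{lem}\label{lem:poisson}
Let $\chi$ be a cut-off function equal to 1 near $p$. For each small $\delta\ge0$, the metric $g_\delta$ has a unique Poisson kernel $P$ with pole $p$, and uniformly in $\delta$,
\begin{equation}\label{eq:P}
\bigl|P-\chi\varphi^2|w|^{-4}\bigr|\lesssim\varphi^2r^{-4}.
\end{equation}
If $\delta>0$, then $h=\sqrt P$ is a smooth defining function on $\Xbar\setminus\{p\}$, and near $p$
\begin{equation}\label{eq:h}
h=\varphi|w|^{-2}(1+\E4).
\end{equation}
\end{lem}

\begin{proof}
In the model, a function $f$ of $w$ satisfies $\Delta(\varphi_0^2f)=\frac12\varphi_0^3(y\Delta_{\mathbb R^2}f+4f_y)$, where $y=\im w$. Since $\lambda^{-2}\varphi(\lambda z,\lambda^2w)=\varphi_0+O(\lambda^4)$ in $C^\infty$, the Laplacian of $\omega_F$ satisfies near $p$
\begin{align*}
\Delta(\varphi^2|w|^{-s})&=\varphi^3\bigl(\tfrac12s(s-4)\,y\,|w|^{-s-2}+\E{2-2s}\bigr),\\
\Delta(\varphi^3|w|^{-3})&=3\varphi^3|w|^{-3}+O(\varphi^4|w|^{-4}).
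\end{align*}
Passing from $\omega_F$ to $g_\delta$ changes the Laplacian of each of these functions by at most $O(\varphi^2)$ times the function. As $\varphi\lesssim r^2$, the case $s=4$ gives
$$
|\Delta(\chi\varphi^2|w|^{-4})|\lesssim\varphi^3r^{-6}.
$$
Also $\varphi\le2y+O(r^6)$. So for a small fixed $\eps>0$, the function $B_1=\varphi^2|w|^{-2}-\eps\varphi^3|w|^{-3}$ is positive and has $\Delta B_1\le-\eps\varphi^3r^{-6}$ near $p$. Cut it off, and add a large multiple of $B_0$. This gives a positive function $B\lesssim\varphi^2r^{-4}$ with $-\Delta B\gtrsim\varphi^3r^{-6}$ on $X$.

By exhaustion there is now a function $P_1$ with $|P_1|\lesssim B$ such that $P=\chi\varphi^2|w|^{-4}+P_1$ is harmonic. It is positive near $p$ and tends to zero on the rest of the boundary, so it is positive. If $P'$ is another Poisson kernel, the maximum principle gives $P'\le(1+\eps)P$ and $P\le(1+\eps)P'$ for every $\eps>0$.

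Let $\delta>0$. Lemma~\ref{lem:reg}, applied to $P$, shows that $P/\varphi^2$ is smooth and positive on $\Xbar\setminus\{p\}$. Applied to the dilates $P_1(\lambda z,\lambda^2w)$, it shows that $P_1\in\varphi^2\E{-4}$. This is \eqref{eq:h}.
\end{proof}

\section{A model case} \label{sect:eg}

Suppose $\hM$ is the standard sphere. In this section only, we put $p$ at infinity and let $r=|w|^{1/2}$ on $\mathbb H^1$. Then $\theta=U^2\theta_0$, with $\Delta_bU\ge0$ and $U=1+mr^{-2}+o(r^{-2})$.

If $\Lambda=\emptyset$, then \eqref{eq:parts} with $f=G$ bounds the energy of $u=1/U$ by $8\pi m$. The Sobolev inequality for $\theta_0$ then bounds the $\theta_0$-volume of $\{u\le3/4\}$ by $Cm^2$. By the coarea formula, some level set $\{u=s\}$ with $1/2<s<3/4$ has area at most $Cm^{3/2}$. The general proof follows this pattern, with $\theta_h$ in the role of $\theta_0$.

The Schwarzschild model is $U=1+mr^{-2}$, with $\Lambda=\{0\}$.

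\begin{prop}
In the Schwarzschild model, $\cA(\Lambda)$ is the area of the sphere $\{r^2=m\}$. There is a scalar-flat contact form $U^2\theta_0$ with the same mass and with strictly larger $\cA(\Lambda)$.
\end{prop}

\begin{proof}
Take $m=1$, and write $w=r^2e^{i\vartheta}$ with $0\le\vartheta\le\pi$. For functions of $w$ we have $|\nabla_bf|^2=\im w\,|\nabla_{\mathbb R^2}f|^2$. Hence $\nabla_br\perp\nabla_b\vartheta$. The $\theta_0$-area element of $\{r=1\}$, integrated over $\arg z$, is $4\pi\sqrt{\sin\vartheta}\,d\vartheta$.

Let $\nu=\nabla_br/|\nabla_br|$. Since $\nabla_br^{-2}$ is divergence free, so is $r^{-3}a(\vartheta)\nu$ for every $a\in C_c^\infty(0,\pi)$. Suppose $U$ depends only on $w$ and $0\in\Lambda$. If $0\le a(\vartheta)\le\inf_r(rU)^3$, this field has length at most $U^3$. Comparing its fluxes through $\{r=1\}$ and through any surface enclosing $\Lambda$, we get
\begin{equation}\label{eq:calib}
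\cA(\Lambda)\ge4\pi\int_0^\pi\inf_{r>0}(rU)^3\,\sqrt{\sin\vartheta}\,d\vartheta .
\end{equation}
For $U=1+r^{-2}$ the infimum is $8$, attained at $r=1$. This proves the first assertion.

Now let $0<s<1$, and put
$$
U=1+(1-\eps)|w|^{-1}+\eps\Pi,\qquad \Pi=\tfrac12\bigl(|w-s|^{-1}+|w+s|^{-1}\bigr).
$$
This is scalar-flat away from its three poles, and has mass 1. Uniformly in $\vartheta$,
$$
\inf_r rU=2+\eps(\Pi-1)|_{r=1}+O(\eps^2),\qquad (\Pi-1)|_{r=1}=\tfrac12s^2(3\cos^2\vartheta-1)+O(s^4).
$$
The mean of $\cos^2\vartheta$ with respect to $\sqrt{\sin\vartheta}\,d\vartheta$ is $2/5>1/3$. So if we choose $s$ small and then $\eps$ small, the right side of \eqref{eq:calib} exceeds its Schwarzschild value.
\end{proof}

\section{Reduction to a mass formula and a Sobolev inequality} \label{sect:red}

Suppose for the moment that $X$ is Stein, $\Lambda=\emptyset$, and $\delta>0$ is small. Let $h$ be the height for $g_\delta$, and define
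$$
\tthe=\theta_h=u^2\theta .
$$
By \eqref{eq:h}, $\tthe=f^2\hthe$ with $f=r^{-2}+\E2$. In particular $u\to1$ at $p$. Put
$$
b=-\log h,\qquad q=|\partial b|^2,\qquad \sigma=1-q,\qquad D_{ij}=b_{ij}+b_ib_j,\qquad E_{i\bar j}=b_{i\bar j}-q\,g_{i\bar j}.
$$
Since $e^{-2b}$ is harmonic, $\Delta b=2q$, so $E$ is trace free. In the model, $\sigma$, $D$ and $E$ all vanish. By the gradient estimate of Cheng and Yau (see \cite{Li}), $q\le C$ once $|S|\le1$. We measure the deviation from the model by
$$
\mu=\int_Xh\,\bigl(|D|^2+3|E|^2+|S|\bigr)\,dV .
$$

\begin{prop}\label{prop:mass}
We have
$$
32\pi m=4\cD_\theta(u)+\int_MR_\theta u^2\,dV_\theta+\int_Xh\,\bigl(|D|^2+3|E|^2+S_{j\bar k}b_kb_{\bar j}\bigr)\,dV .
$$
\end{prop}

\begin{prop}\label{prop:sob}
If $\delta$ is small enough, then every $v\in C_c^\infty(M)$ with $0\le v\le1$ satisfies
$$
\int_{\{v=1\}}dV_{\tthe}\le C\bigl(\cD_{\tthe}(v)+\mu\bigr)^2 .
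$$
\end{prop}

We postpone the proofs to Sections~\ref{sect:formula} and~\ref{sect:sob}. By \eqref{eq:S} and \eqref{eq:P}, the integral $\int_Xh|S|\,dV$ is bounded by a multiple of the integral of $r^{-4}$ over $\{\varphi\le2\delta\}$, against a smooth measure on $\Xbar$. This tends to zero with $\delta$. So if $R_\theta\ge0$, Proposition~\ref{prop:mass} gives
\begin{equation}\label{eq:small}
4\cD_\theta(u)+\mu\le32\pi m+o(1)\qquad\text{as }\delta\to0 .
\end{equation}
The following lemma will remove the Stein hypothesis.

\begin{lem}\label{lem:stein}
Suppose $\Lambda=\emptyset$ and $R_\theta\ge0$, but $X$ need not be Stein. Then the CR structure of $\hM$ is a smooth limit of CR structures $J_k$, with the same contact distribution, that bound Stein surfaces. They have asymptotically flat contact forms $\theta_k$ with $R_{\theta_k}\ge0$, such that $\theta_k/\theta\to1$ uniformly and $m_k\to m$. Also $A_k\to A$ uniformly in $p$.
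\end{lem}

\begin{proof}
After blowing down, $X$ contains no exceptional curve of the first kind. By the theorem of Bogomolov and de Oliveira \cite{BdO}, the complex structure near $\Xbar$ is then a smooth limit of complex structures for which $X$ is Stein. By Gray's theorem we may keep the contact distribution on $\hM$ fixed. Choose normal coordinates and contact forms for $J_k$ that converge to the given ones. Then $r_k/r\to1$ uniformly, and $\hL_k$ is positive for large $k$.

We have $\hL W=32\pi\delta_p+\rho$ with $0\le\rho\in\E{\tau-2}$. Define $W_k$ by $\hL_kW_k=32\pi\delta_p+\rho$. Then $W_k>0$, and $\theta_k=W_k^2\hthe_k$ has non-negative curvature. The functions $e_k=W_k-r_k^{-2}$ solve $\hL_ke_k=\rho+\rho_k$, where the $\rho_k$ are uniformly bounded and converge pointwise. So the right sides converge in $L^s$ for some $s>2$, and $2$ is half the homogeneous dimension. By the De Giorgi-Moser estimates, the $e_k$ are uniformly H\"older continuous and converge uniformly to $W-r^{-2}$. Interior estimates at scale $r$ give $e_k-e_k(p)\in\E{\tau'}$ for some $\tau'>0$, and $m_k=e_k(p)\to m$. When $\rho=0$, all of this is uniform in $p$.
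\end{proof}

By \eqref{eq:small} and the lemma, $m\ge0$ whenever $\Lambda=\emptyset$ and $R_\theta\ge0$. In particular $A\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
In Lemma~\ref{lem:stein}, the areas and energies for $\theta_k$ differ from those for $\theta$ by factors that tend uniformly to 1. So we may assume $X$ is Stein. Let $\phi$ be admissible for $\cp(K)$ and let $\eps>0$. Put $\ell=m+\cD_\theta(\phi)+\eps$. By \eqref{eq:small} we can fix $\delta$ so small that $\cD_\theta(u)+\mu\le C\ell$.

The function
$$
\Xi=\phi^2+4(u-1)^2
$$
tends to $0$ at $p$ and is at least 1 on $K$. On $\{\Xi<1\}$ we have $\frac12<u<\frac32$ and $|\nabla_b\Xi|\le2|\nabla_b\phi|+4|\nabla_bu|$.

Apply Proposition~\ref{prop:sob} to $v=\eta(\Xi)$, where $\eta$ is a fixed smooth function that increases from $0$ on $[0,\frac14]$ to $1$ on $[\frac12,\infty)$. Since $\cD_{\tthe}(v)\le C\ell$, the set $\{\frac12\le\Xi<1\}$ has volume at most $C\ell^2$ for $\tthe$, and hence also for $\theta$. By the coarea formula and the Cauchy-Schwarz inequality,
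$$
\int_{1/2}^1\Area(\{\Xi=s\})\,ds=\int_{\{1/2<\Xi<1\}}|\nabla_b\Xi|\,dV_\theta\le C\ell^{3/2}.
$$
So for some regular value $s\in(\frac12,1)$, the set $U=\{\Xi>s\}$ contains $K$ and has $\Area(\partial U)\le C\ell^{3/2}$. Now let $\eps\to0$ and take the infimum over $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:penrose}]
Let $\gamma$ be smooth, concave and non-decreasing, with $\gamma(s)=s$ for $s\le2$ and $\gamma$ constant for $s\ge3$. Then $W'=G\,\gamma(W/G)$ extends smoothly across $\Lambda$. Since $\hL G=0$ away from $p$,
$$
\hL W'=\gamma'\,\hL W-4G\gamma''\,|\nabla_b(W/G)|^2\ge0 .
$$
So $\theta'=W'^2\hthe$ is asymptotically flat with one end, non-negative curvature and mass $m$. It equals $\theta$ outside the compact set $K=\{W'\ge2G\}$, which contains $\Lambda$.

By \eqref{eq:parts} with $f=G$,
\begin{equation}\label{eq:lapse}
4\cD_{\theta'}(G/W')\le32\pi(m-A)\le32\pi m .
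\end{equation}
The function $2(1-G/W')$ is admissible for $K$, so $\cp(K)\le32\pi m$. Now apply Theorem~\ref{thm:cap} to $\theta'$ and $K$. A surface that encloses $K$ also encloses $\Lambda$, and has the same area for $\theta$ and $\theta'$.
\end{proof}

\section{Proof of the mass formula} \label{sect:formula}

We keep the notation of Proposition~\ref{prop:mass}. For a $(1,0)$ form $\alpha$, write
$$
\dv_h\alpha=h^{-1}\dv(h\alpha)=\dv\alpha-\langle\alpha,\partial b\rangle .
$$

\begin{lem}\label{lem:div}
Suppose that $|\alpha|\lesssim\varphi r^2$ near $p$, and that $h^{-1}\langle\alpha,\partial b\rangle$ extends continuously to a function $a$ on $M$. If $h\dv_h\alpha$ is the sum of a non-negative function and an integrable one, then
$$
\int_Xh\dv_h\alpha\,dV=\int_Ma\,dV_{\tthe}.
$$
\end{lem}

\begin{proof}
Multiply $h\alpha$ by an increasing cut-off $\eta(r/\lambda)$ that vanishes near $p$. Apply the divergence theorem on $\{h>\eps\}$, and let $\eps\to0$. Near $M$ we have $dV=(1+O(h))\,h^{-3}|dh\wedge\tthe\wedge d\tthe|$, so the boundary term tends to $\int\eta a\,dV_{\tthe}$.

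By \eqref{eq:metric}, the derivative of the cut-off has length $O(\varphi^{1/2}/\lambda)$. Since $h\lesssim\varphi r^{-4}$, it contributes at most a multiple of
$$
\lambda^{-3}\int_{\{r\le2\lambda\}}\varphi^{-1/2}\,d\varphi\,dV_{\hthe}\lesssim\lambda^2 .
$$
Finally $a=O(r^6)$ is integrable for $dV_{\tthe}$, and we let $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Let $D_i=D_{ij}b_{\bar j}$ and $E_i=E_{i\bar j}b_j$. From $\Delta b=2q$ and the Ricci identity $b_{ij\bar i}=(\Delta b)_j+R_{j\bar k}b_k$, we obtain
\begin{equation}\label{eq:first}
q_i=D_i+E_i,\qquad E_{i\bar j,\bar i}=q_{\bar j},\qquad D_{ij,\bar i}=2q_j+E_j-3\sigma b_j+S_{j\bar k}b_k .
\end{equation}
Put $\mathsf d=\re D_ib_{\bar i}$ and $\mathsf e=E_ib_{\bar i}$. Then \eqref{eq:first} gives
\begin{align*}
\dv_h(D_i)&=|D|^2+3\mathsf e-3\sigma q+S_{j\bar k}b_kb_{\bar j},\\
\dv_h(E_i)&=|E|^2+\mathsf d,\\
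\dv_h(\sigma b_i)&=-\mathsf d-\mathsf e+\sigma q .
\end{align*}
So the form $\alpha_i=D_i+3E_i+3\sigma b_i=-\sigma_i+2E_i+3\sigma b_i$ satisfies
\begin{equation}\label{eq:key}
\dv_h\alpha=|D|^2+3|E|^2+S_{j\bar k}b_kb_{\bar j}.
\end{equation}

We turn to the boundary terms. Near $M$, the form $i\ddbar b-\omega$ is smooth up to the boundary. By \eqref{eq:metric}, $\sigma\in hC^\infty$, and the gradient of $b$ is $h$ times a smooth vector field. Therefore
\begin{equation}\label{eq:bdry}
|\sigma|+|\partial\sigma|+|E|=O(h),\qquad \langle\partial\sigma,\partial b\rangle=-\sigma+O(h^2),\qquad \mathsf e=\sigma+O(h^2).
\end{equation}
It follows that $\langle\alpha,\partial b\rangle=6\sigma+O(h^2)$.

To identify $\sigma$, write $h=e^\psi\varphi$ with $\varphi$ as in \eqref{eq:metric}, and let $s$ be the boundary value of $\sigma/\varphi$. Since $\Delta\log\varphi=-2$, the equation $\Delta b=2q$ says that $\Delta\psi=2\sigma$. The two formulas in \eqref{eq:metric} then give
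$$
s=\kappa-2\re\xi\psi-|Z\psi|^2,\qquad 2s=-\tfrac12\Delta_b\psi-\re\xi\psi .
$$
Eliminating $\re\xi\psi$, we find
$$
-6s=2\kappa+2\Delta_b\psi-2|Z\psi|^2=e^{-\psi/2}L_{\theta_\varphi}e^{\psi/2}=e^\psi R_{\tthe}.
$$
Thus $h^{-1}\langle\alpha,\partial b\rangle\to-R_{\tthe}$ on $M$.

Near $p$, dilate by $(z,w)\mapsto(\lambda z,\lambda^2w)$. By \eqref{eq:h}, the rescaled $\varphi$ and $h$ differ from $\varphi_0$ and $\varphi_0|w|^{-2}$ by $O(\lambda^4)$ in $C^\infty$. For the latter pair $\sigma=0$ and $E=0$. So the first bound in \eqref{eq:bdry} holds after dilation with an extra factor $\lambda^4$, that is,
\begin{equation}\label{eq:pole}
|\sigma|+|\partial\sigma|+|E|\lesssim\varphi r^2 .
\end{equation}
Lemma~\ref{lem:div} now applies to \eqref{eq:key}, and shows that
$$
\int_Xh\,\bigl(|D|^2+3|E|^2+S_{j\bar k}b_kb_{\bar j}\bigr)\,dV=-\int_MR_{\tthe}\,dV_{\tthe}=-\int_Mf\hL f\,dV_{\hthe}.
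$$
Since $f=r^{-2}+\E2$, the proposition follows from \eqref{eq:parts} with $a=0$.
\end{proof}

\section{Non-collapsing and stability} \label{sect:stab}

The following theorem combines the $L^2$ curvature bound of Cheeger and Naber \cite{CN} with the orbifold compactness theory of Anderson \cite{An} and of Bando, Kasue and Nakajima \cite{BKN}.

\begin{thm}[\cite{An,BKN,CN}]\label{thm:cn}
Let $(X_k,g_k,x_k)$ be complete Riemannian 4-manifolds with $\inf_k\Vol B(x_k,1)>0$, such that $\sup|\mathrm{Ric}-\lambda g_k|\to0$ for a fixed $\lambda$. Then a subsequence converges in the pointed measured Gromov-Hausdorff sense to a complete Einstein orbifold. Its singular points are isolated, and their groups are non-trivial and act freely on $\mathbb S^3$. Away from these points the convergence is in $C^{1,\beta}$ for all $\beta<1$, and it is smooth if the $g_k$ are Einstein.
\end{thm}

Let $2v_0$ be the volume of the unit ball in $\CH$. Call a point $x$ \emph{good} if
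$$
q(x)\ge\tfrac12\qquad\text{and}\qquad\Vol B(x,1)\ge v_0 .
$$
The quantities $h,q,D,E,\mu$ make sense for any positive harmonic function $P$ on a complete K\"ahler surface. Multiplying $P$ by a constant multiplies $h$ and $\mu$ by the same factor.

\begin{lem}\label{lem:limit}
Let $X_k$ be complete K\"ahler surfaces with positive harmonic functions $P_k=h_k^2$, such that $\sup|S_k|\to0$ and $\mu_k\to0$. Suppose that $h_k(x_k)=1$, and that $x_k$ and all points of $\{h_k>1\}$ are good. Then a subsequence of $(X_k,x_k,h_k)$ converges to $\CH$ with the function $\varphi_0$. The convergence is in $C^{1,\beta}$, and it is smooth if $S_k=0$.
\end{lem}

\begin{proof}
Take the limit $X_\infty$ given by Theorem~\ref{thm:cn}. By the gradient estimate, the $\log P_k$ are uniformly Lipschitz. So we may assume that $P_k$ converges locally uniformly to a positive function $P$, and in $C^2$ on the regular part. The regular part is connected and K\"ahler-Einstein, $P$ is harmonic there, and $D=E=0$.

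The function $P$ is not constant. Otherwise the gradient estimate, applied to $P_k-\inf_{B(x_k,2)}P_k$, would give $q_k(x_k)\to0$. By \eqref{eq:first}, $q$ is constant and $\sigma q=0$. Hence $q=1$.

At a singular point, $P$ would lift to a smooth invariant harmonic function. Its gradient at the origin would be a non-zero invariant vector, which is impossible. So $X_\infty$ is smooth.

We now have $b_{ij}=-b_ib_j$ and $b_{i\bar j}=g_{i\bar j}$. Commuting derivatives gives
$$
R_{i\bar lj\bar k}\,b_l=-g_{i\bar k}b_j-g_{j\bar k}b_i .
$$
So in a frame whose first vector is the gradient of $b$, every component of the Bochner tensor with an index $1$ or $\bar1$ vanishes. The remaining component vanishes because the tensor is trace free. Thus $X_\infty=\CH/\Gamma$ for a group $\Gamma$ acting freely. The equations for $b$ determine it from its 1-jet at one point, so we may assume that $h$ lifts to $\varphi_0$. Then $\Gamma$ consists of Heisenberg translations composed with rotations in $z$.

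Suppose $\Gamma$ contains some $\gamma\ne1$. It has infinite order, since an isometry of finite order has a fixed point. The distance by which $\gamma$ moves the point $(0,is)$ tends to zero as $s\to\infty$. So the volume of the unit ball about the image of this point in $X_\infty$ tends to zero. But unit balls centered in $\{h>1\}$ have volume at least $v_0$. Hence $\Gamma$ is trivial.
\end{proof}

\begin{prop}\label{prop:good}
There are absolute constants $c_0,C_0$ with the following property. If $X$ is Stein, $\delta>0$ and $\sup|S|\le c_0$, then every point with $h(x)>C_0\mu$ is good.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of points where $q\le\frac12$ or $\Vol B(x,1)\le v_0$. As $x\to\hM$ we have $q\to1$, by \eqref{eq:bdry} and \eqref{eq:pole}. Also $\Vol B(x,1)\to2v_0$, since dilates of $\omega_F$ about boundary points converge to the model. So $\mathcal B$ is compact.

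If the proposition fails, there is a sequence of examples with $\sup|S_k|\to0$, in which the maximum of $h_k$ on $\mathcal B_k$ exceeds $k\mu_k$. Let $x_k$ be a point where this maximum is attained, and rescale so that $h_k(x_k)=1$. Then $\mu_k\to0$, and all points of $\{h_k>1\}$ are good. Since $P_k$ has no local maximum, $x_k$ is a limit of such points, so it too is good.

By Lemma~\ref{lem:limit}, along a subsequence $q_k(x_k)\to1$ and $\Vol B(x_k,1)\to2v_0$. This contradicts $x_k\in\mathcal B_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By \eqref{eq:lapse}, $A\le m$, so it suffices to treat $W=G$. By \eqref{eq:P} and uniqueness, the Poisson kernel of $g_\delta$ converges to that of $g$, smoothly on compact sets, as $\delta\to0$. By \eqref{eq:small} and Fatou's lemma, $\mu\le32\pi m$ for the metric $g$. By \eqref{eq:small} and Proposition~\ref{prop:good}, every point with $h>32\pi C_0m$ is good for $g$.

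If the theorem failed for some $\eps$, there would be counterexamples with $h_k(x_k)>km_k$. After rescaling so that $h_k(x_k)=1$, they satisfy the hypotheses of Lemma~\ref{lem:limit} with $S_k=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
(a) Let $P_p$ be the Poisson kernel of $g$ with pole $p$, normalized by $\hthe$ at $p$. The bound \eqref{eq:P} is uniform in $p$, so by uniqueness $P_p$ depends continuously on $p$. The function
$$
\Pi(x)=\int_{\hM}P_p(x)\,dV_{\hthe}(p)
$$
is harmonic. Let $\varphi$ induce $\hthe$, and let $s=\varphi(x)$ be small. By \eqref{eq:P}, $P_p(x)\ge cs^{-2}$ for all $p$ in a non-isotropic ball of radius $\sqrt s$, whose volume is at least $cs^2$. These constants are absolute, because the geometry at that scale tends to the model as $s\to0$. So $\Pi\ge c$ near $\hM$, and hence on $X$.

If $\mathfrak m(\hM)<\eps'$, it follows that for each $x$ there is a $p$ with $P_p(x)>(c/\eps')A(p)^2$. Choose $\eps'=c/C_\eps^2$, and apply Theorem~\ref{thm:stab} with $W=G$.

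(b) By Lemma~\ref{lem:stein} we may assume $X$ is Stein. By (a), $g$ has negative sectional curvature if $c$ is small, so $\pi_1(X)$ is torsion free. It is a quotient of $\pi_1(\hM)$, because a Stein surface has no handles of index greater than 2. Hence it is trivial, and $X$ is diffeomorphic to $\mathbb R^4$. Then $X$ is simply connected at infinity, so $\pi_1(\hM)$ is trivial. We conclude by the Poincar\'e conjecture, proved by Perelman.
\end{proof}

\section{Proof of the Sobolev inequality} \label{sect:sob}

It remains to prove Proposition~\ref{prop:sob}. Take $\delta>0$ so small that $\sup|S|\le\min(1,c_0)$. Let $F$ be the harmonic extension of $v$ from Lemma~\ref{lem:dir}. Then $0\le F\le1$, and $|\partial F|\le C$ by the gradient estimate. Put
$$
N=F_ib_{\bar i},\qquad H_{ij}=F_{ij}+b_iF_j+b_jF_i,\qquad \ell=\cD_{\tthe}(v)+\mu .
$$
We may assume $\ell>0$, since otherwise $v=0$.

\begin{lem}\label{lem:ext}
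We have
$$
\int_Xh\,\Bigl(\frac{|N|^2}{q}+|\partial F|^4\Bigr)\,dV\le C\ell ,
$$
where $|N|^2/q$ is read as $0$ when $q=0$.
\end{lem}

\begin{proof}
All integrals are over $X$, with respect to $dV$. We first check that Lemma~\ref{lem:div} applies to the forms used below. Near $p$, the function $F$ and its covariant derivatives are $O(\varphi^2)$, and $\sigma$ satisfies \eqref{eq:pole}. Near $M$, \eqref{eq:metric} and Lemma~\ref{lem:dir} give
\begin{equation}\label{eq:F}
|\partial F|^2=\tfrac12h|\nabla_bv|^2+O(h^2),\qquad |N|+|\partial N|+|F_{i\bar j}|=O(h),
\end{equation}
where $\nabla_b$ refers to $\tthe$. Direct differentiation gives
\begin{equation}\label{eq:N}
N_j=H_{ij}b_{\bar i}-Nb_j+E_{j\bar i}F_i ,
\end{equation}
so $H_{ij}b_{\bar i}=O(h)$ as well. In particular, the integrals
$$
I_1=\int h\,\bigl(|N|^2+|F_{i\bar j}|^2\bigr),\qquad I_2=\int h\,|\partial F|^4
$$
are finite.

\noindent\textbf{Step 1: terms involving $\sigma$.} By \eqref{eq:first} and $q\le C$, we have $\int h|\partial\sigma|^2\le C\mu$. The forms $\sigma^2\partial b$ and $\sigma^2F\partial F$ have no boundary term in Lemma~\ref{lem:div}, and
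\begin{align*}
\dv_h(\sigma^2\partial b)&=q\sigma^2+2\sigma\langle\partial\sigma,\partial b\rangle,\\
\dv_h(\sigma^2F\partial F)&=\sigma^2|\partial F|^2+\sigma F\,\langle2\partial\sigma-\sigma\partial b,\partial F\rangle .
\end{align*}
The Cauchy-Schwarz inequality gives in turn
\begin{equation}\label{eq:sigma}
\int hq\sigma^2\le C\mu,\qquad\int h\sigma^2|\partial F|^2\le C\mu .
\end{equation}
Since $q+\sigma=1$, we have $|\sigma|\le q|\sigma|+\sigma^2$. Therefore
\begin{equation}\label{eq:err}
\int h\,\bigl(|\sigma|+|E|+|S|\bigr)|\partial F|^2\le C\sqrt{\mu I_2}+C\mu .
\end{equation}

\noindent\textbf{Step 2: two divergence identities.} Write
$$
T=\re F_{j\bar i}b_iF_{\bar j},\qquad T'=\re H_{ij}b_{\bar i}F_{\bar j},\qquad E[F]=E_{j\bar i}F_iF_{\bar j},
$$
and define $S[F]$ in the same way. The Ricci identity gives
$$
H_{ij,\bar i}=-3\sigma F_j+F_{j\bar i}b_i+(E_{j\bar i}+S_{j\bar i})F_i .
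$$
Using this, \eqref{eq:N}, $\Delta F=0$ and $\Delta b=2q$, we compute
\begin{align*}
\dv_h\bigl(|\partial F|^2b_i-\overline NF_i\bigr)&=T+|N|^2-E[F],\\
\dv_h\bigl(F_{i\bar j}F_j\bigr)&=|F_{i\bar j}|^2-T,\\
\dv_h\bigl(H_{ij}F_{\bar j}\bigr)&=|H|^2+T-3T'-3\sigma|\partial F|^2+E[F]+S[F],\\
\dv_h\bigl(\overline NF_i\bigr)&=T'-2|N|^2+E[F].
\end{align*}
By \eqref{eq:F} and \eqref{eq:N}, the boundary term $a$ of Lemma~\ref{lem:div} is $\frac12|\nabla_bv|^2$ for the first form, and zero for the other three. The sum of the first two lines gives
\begin{equation}\label{eq:I1}
I_1=\tfrac12\cD_{\tthe}(v)+\int h\,E[F].
\end{equation}
Adding the second line, the third, and three times the fourth, we get
\begin{equation}\label{eq:H}
\int h\,\bigl(|H|^2+|F_{i\bar j}|^2\bigr)=\int h\,\bigl(6|N|^2+3\sigma|\partial F|^2-4E[F]-S[F]\bigr).
\end{equation}

\noindent\textbf{Step 3: conclusion.} Since $F_{ij}F_{\bar i}F_{\bar j}=H_{ij}F_{\bar i}F_{\bar j}-2\overline N|\partial F|^2$ and $|F|\le1$,
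$$
\Bigl|\dv_h\bigl(F|\partial F|^2\partial F\bigr)-|\partial F|^4\Bigr|\le C|\partial F|^2\bigl(|H|+|F_{i\bar j}|+|N|\bigr).
$$
Again there is no boundary term, so $I_2\le CI_1+C\int h|H|^2$. Together with \eqref{eq:err}, \eqref{eq:I1} and \eqref{eq:H}, this gives
$$
I_1+I_2\le C\ell+C\sqrt{\mu I_2},
$$
and hence $I_1+I_2\le C\ell$.

Finally, $|N|^2/q\le2|N|^2$ where $q\ge\frac12$, and $|N|^2/q\le|\partial F|^2\le4\sigma^2|\partial F|^2$ elsewhere. The lemma now follows from \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sob}]
Suppose $h(x)>C_0\mu$. By Proposition~\ref{prop:good}, $\Vol B(x,1)\ge v_0$. On this ball $h$ is comparable to $h(x)$, since $q\le C$. Bochner's formula gives $\Delta|\partial F|^2\ge-C|\partial F|^2$. So by the mean value inequality under a lower Ricci bound (see \cite{Li}) and Lemma~\ref{lem:ext},
$$
|\partial F(x)|^4\le C\int_{B(x,1)}|\partial F|^4\,dV\le\frac{C\ell}{h(x)} .
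$$

Follow the gradient line of $h$ upwards from $x$. Along it $q\ge\frac12$, so it has bounded speed when parametrized by $\log h$. Thus $h\to\infty$ along the line, which therefore converges to $p$, where $F=0$. Integrating the last bound along the line, we get
$$
F(x)\le C\bigl(\ell/h(x)\bigr)^{1/4}.
$$
Hence there is an absolute constant $C_1$ such that $\phi=\max(F-\frac12,0)$ vanishes wherever $h\ge h_1:=C_1\ell$. It also vanishes near $p$.

Since $\dv(h^2\partial b)=0$, and $h\le h_1$ on the support of $\phi$,
$$
\dv\Bigl(h^2\Bigl(1+\frac h{h_1}\Bigr)\phi^2\,\partial b\Bigr)
=-\frac{h^3q\phi^2}{h_1}+2h^2\Bigl(1+\frac h{h_1}\Bigr)\phi\re N
\le4h_1h\,\frac{|N|^2}{q}.
$$
Integrating, and using Lemmas~\ref{lem:div} and~\ref{lem:ext}, we obtain
$$
\frac14\int_{\{v=1\}}dV_{\tthe}\le\int_M\phi^2\,dV_{\tthe}\le Ch_1\ell=CC_1\ell^2 .
$$
This proves Proposition~\ref{prop:sob}, and with it Theorems~\ref{thm:penrose} and~\ref{thm:cap}.
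\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKK} B. Allen, E. Bryden, D. Kazaras and M. Khuri, \emph{Proof of the spacetime Penrose inequality with suboptimal constant in the asymptotically flat and asymptotically hyperboloidal regimes}, preprint, 2025.

\bibitem{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990), 429--445.

\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.

\bibitem{BdO} F. A. Bogomolov and B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. \textbf{207} (1997), 25--41.

\bibitem{Br} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

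\bibitem{BKKS} H. L. Bray, D. Kazaras, M. Khuri and D. Stern, \emph{Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds}, J. Geom. Anal. \textbf{32} (2022), 184.

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015), 1093--1165.

\bibitem{Ch} J.-H. Cheng, \emph{Positive mass theorem and the Yamabe equation on CR manifolds}, arXiv:2606.19801.

\bibitem{CC} J.-H. Cheng and H.-L. Chiu, \emph{Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds}, Adv. Math. \textbf{404} (2022), 108446.

\bibitem{CCK} J.-H. Cheng, H.-L. Chiu and W.-T. Kao, \emph{A Reilly-type inequality for CR Dirac operators on CR manifolds and applications}, arXiv:2609.29077.

\bibitem{CCY} J.-H. Cheng, H.-L. Chiu and P. Yang, \emph{Uniformization of spherical CR manifolds}, Adv. Math. \textbf{255} (2014), 182--216.

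\bibitem{CHMY} J.-H. Cheng, J.-F. Hwang, A. Malchiodi and P. Yang, \emph{Minimal surfaces in pseudohermitian geometry}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005), 129--177.

\bibitem{CMY} J.-H. Cheng, A. Malchiodi and P. Yang, \emph{A positive mass theorem in three dimensional Cauchy-Riemann geometry}, Adv. Math. \textbf{308} (2017), 276--347.

\bibitem{CMY2} J.-H. Cheng, A. Malchiodi and P. Yang, \emph{On the Sobolev quotient of three-dimensional CR manifolds}, Rev. Mat. Iberoam. \textbf{39} (2023), 2017--2066.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{vC} C. van Coevering, \emph{K\"ahler-Einstein metrics on strictly pseudoconvex domains}, Ann. Global Anal. Geom. \textbf{42} (2012), 287--315.

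\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025), 287--319.

\bibitem{EMM} C. L. Epstein, R. B. Melrose and G. A. Mendoza, \emph{Resolvent of the Laplacian on strictly pseudoconvex domains}, Acta Math. \textbf{167} (1991), 1--106.

\bibitem{Fe} C. Fefferman, \emph{Monge-Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. \textbf{103} (1976), 395--416.

\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Smooth solutions of degenerate Laplacians on strictly pseudoconvex domains}, Duke Math. J. \textbf{57} (1988), 697--720.

\bibitem{HJ} L. Habermann and J. Jost, \emph{Green functions and conformal geometry}, J. Differential Geom. \textbf{53} (1999), 405--442.

\bibitem{He} M. Herzlich, \emph{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. \textbf{188} (1997), 121--133.

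\bibitem{HY1} C.-Y. Hsiao and P.-L. Yung, \emph{Solving the Kohn Laplacian on asymptotically flat CR manifolds of dimension 3}, Adv. Math. \textbf{281} (2015), 734--822.

\bibitem{HY2} C.-Y. Hsiao and P.-L. Yung, \emph{Solution of the tangential Kohn Laplacian on a class of non-compact CR manifolds}, arXiv:1808.07212.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{JL} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

\bibitem{LM} J. M. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge-Amp\`ere equation}, Acta Math. \textbf{148} (1982), 159--192.

\bibitem{Le} L. Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. \textbf{121} (1995), 335--353.

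\bibitem{Li} P. Li, \emph{Geometric analysis}, Cambridge University Press, 2012.

\bibitem{LL} S.-Y. Li and H.-S. Luk, \emph{An explicit formula for the Webster pseudo-Ricci curvature on real hypersurfaces and its application for characterizing balls in $\mathbb C^n$}, Comm. Anal. Geom. \textbf{14} (2006), 673--701.

\bibitem{Lig} E. Ligocka, \emph{On the Forelli-Rudin construction and weighted Bergman projections}, Studia Math. \textbf{94} (1989), 257--272.

\bibitem{Mu} O. Munteanu, \emph{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds}, J. Differential Geom. \textbf{83} (2009), 163--187.

\bibitem{Ta} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. \textbf{169} (2020), 3417--3438.

\end{thebibliography}
\end{document}
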